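\documentclass[12pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}_+}
\newcommand{\Id}{\mathbb{I}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\qc}{\mathrm{qc}}
\newcommand{\Adj}{\operatorname{Adj}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mean}{\operatorname*{mean}}

\title{Quasiconvexity, existence and partial regularity\\
for homeomorphic deformations\\ in nonlinear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

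\begin{document}
\maketitle

\begin{abstract}
\noindent
We consider stored-energy functions that blow up under compression and control
a deformation and its inverse equally, the model growth being
$|F|^p+|\Adj F|^p/(\det F)^{p-1}$ with $p>n$. In every dimension $n\ge2$ we prove that
the total energy is weakly lower semicontinuous if and only if the stored-energy function is
$W^1_p$-quasiconvex. This gives homeomorphic minimizers without polyconvexity,
and a relaxation formula. Under strong quasiconvexity, every minimizer is a local
$C^1$-diffeomorphism on an open set of full measure.
The main tool is a theorem which makes a deformation close to the identity
equal to the identity across a thin layer, keeping the Jacobian positive and the energy under control.

\smallskip\noindent
{\it Keywords:} quasiconvexity, Sobolev homeomorphism, partial regularity, relaxation, nonlinear elasticity.

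\smallskip\noindent
{\it Mathematics Subject Classification} (2020): Primary: 49J45; Secondary: 49N60, 74B20, 46E35.
\end{abstract}

\section*{Introduction}

An equilibrium of a hyperelastic body $\Omega\subset\R^n$, $n\ge2$, is expected to minimize the total energy
\begin{equation*}
 I(\varphi)=\int_\Omega W(D\varphi)\,dx .
\end{equation*}
The stored-energy function $W$ is defined on the set $\M$ of $n\times n$ matrices with positive
determinant, and it has to satisfy
\begin{equation}\label{barrier}
 W(F)\to\infty\quad\text{as }\det F\to0_+ .
\end{equation}
This requirement excludes elasticity from the general theory of multiple integrals.
Suppose instead that $0\le W(F)\le C(1+|F|^p)$ for all matrices. Then $I$ is weakly lower semicontinuous exactly when
$W$ is quasiconvex \cite{Mor,AF}, the quasiconvex envelope of $W$ describes the relaxation of $I$ \cite{Dac},
and strong quasiconvexity makes minimizers smooth outside a closed null set \cite{Ev}.
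The proofs join a given mapping to an affine one by a convex combination in a thin layer.
Such a combination does not respect the sign of the Jacobian $J(x,\varphi)=\det D\varphi(x)$,
so under \eqref{barrier} it may have infinite energy.

Ball's existence theorem \cite{Ball77} avoids the difficulty by assuming that $W$ is
{\it polyconvex}, that is, a convex function of the minors of $F$.
Ball also proved the following \cite{Ball81}. Let $\varphi\in W^1_p(\Omega)$, $p>n$, have positive Jacobian and the
boundary values of a homeomorphism between the closures of two domains $\Omega$, $\Omega'$ with Lipschitz boundaries. If
\begin{equation}\label{ball}
 \int_\Omega\frac{|\Adj D\varphi|^\sigma}{J(x,\varphi)^{\sigma-1}}\,dx<\infty
 \quad\text{for some }\sigma>n,
\end{equation}
then $\varphi$ is a homeomorphism of $\Omega$ onto $\Omega'$. The integral in \eqref{ball} is the
$\sigma$-energy of $\varphi^{-1}$. Iwaniec and Onninen \cite{IO}, and Molchanova and Vodop$'$yanov \cite{MV},
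obtained homeomorphic minimizers down to $p=\sigma=n$ by studying a minimizing sequence together with its inverses.
All these theorems require polyconvexity, and none of them says that a minimizer is smooth anywhere.
Two basic questions thus remain; they are Problems 1 and 3 in Ball's list \cite{Ball02}.
Do minimizers exist for quasiconvex functions satisfying \eqref{barrier}? When are minimizers smooth?

We answer the first question, and the second up to a closed null set, for materials whose
energy controls a deformation and its inverse equally.
Fix $p>n$ and a continuous {\it growth function} $\Phi\colon\M\to[1,\infty)$ such that
\begin{equation}\label{G}
 \Phi(FH)\le C\Phi(F)\Phi(H),\qquad \Phi(F^{-1})\det F\le C\Phi(F),\qquad |F|^p\le C\Phi(F).
\end{equation}
The model is the integrand of $\int|D\varphi|^p+\int|D\varphi^{-1}|^p$, namely
\begin{equation}\label{model}
 \Phi(F)=|F|^p+\frac{|\Adj F|^p}{(\det F)^{p-1}} .
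\end{equation}
We assume that $W$ is continuous and that, for some $c>0$,
\begin{equation}\label{growth}
 c\,\Phi(F)-C\le W(F)\le C\,\Phi(F),\qquad F\in\M .
\end{equation}
Then \eqref{barrier} holds, and finite energy implies \eqref{ball} with $\sigma=p$.
We put $I(\varphi)=\infty$ unless $J(x,\varphi)>0$ almost everywhere (a.e.).
The function $W$ is called {\it quasiconvex} if every affine mapping with gradient in $\M$ minimizes
the energy among all $W^1_p$-mappings with the same boundary values.

\begin{theorem*}[Theorem~\ref{thm:relax} and Corollary~\ref{cor:exist} below]
Let $\Omega$ be a bounded domain with Lipschitz boundary and let $W$ satisfy \eqref{growth}.
The functional $I$ is sequentially weakly lower semicontinuous on $W^1_p(\Omega)$ if and only if $W$ is quasiconvex.
In that case it attains its minimum for any Dirichlet data of finite energy, and the minimizers
are homeomorphisms if the data are a homeomorphism onto a domain with Lipschitz boundary.
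For general $W$, the relaxed energy of a deformation $\varphi$ of finite energy is $\int_\Omega W^{\qc}(D\varphi)\,dx$,
where $W^{\qc}$ is the quasiconvex envelope.
\end{theorem*}

\begin{theorem*}[Theorem~\ref{thm:reg} below]
Let $W\in C^2(\M)$ satisfy \eqref{growth} and be strongly quasiconvex. Then every minimizer is of class
$C^{1,\alpha}$ for all $\alpha<1$, has positive Jacobian and solves the Euler--Lagrange equations on an open
set of full measure.
\end{theorem*}

To our knowledge the second theorem is new even for the polyconvex function \eqref{model} in the plane.
Two restrictions should be noted. First, the middle condition in \eqref{G} fails for a general Ogden material.
It holds once an arbitrarily small multiple of $W(F^{-1})\det F$ is added (Section~\ref{sec:ex}).
Second, our quasiconvexity is the $W^1_p$-quasiconvexity of Ball and Murat \cite{BM}, which is necessary for lower semicontinuity.
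We do not know whether smooth test mappings would give the same notion; for Lavrentiev gaps in elasticity see \cite{AKM,BHMR}.

The closest earlier results on semicontinuity are the following. In the plane, Bene\v{s}ov\'a and Kru\v{z}\'{\i}k \cite{BK}
changed the boundary values of uniformly bi-Lipschitz sequences, and Bene\v{s}ov\'a and Kampschulte \cite{BKa} did so for
uniformly quasiconformal ones. Also in the plane, \cite{AFGKK} proves semicontinuity under
a related condition tested on principal maps. Koumatos, Rindler and Wiedemann \cite{KRW} treated
orientation-preserving sequences for $p<n$, where convex integration is available.
Conti and Dolzmann \cite{CD} proved a relaxation formula under \eqref{barrier} when the quasiconvex envelope is polyconvex.
The regularity theorems under \eqref{barrier} known to us assume some additional regularity of the minimizer \cite{BOP,Foss}.

Both theorems follow from a substitute for the convex combination, Theorem~\ref{thm:cut}.
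Its topological counterpart is the local contractibility theorem of \v{C}ernavski\u{\i} \cite{Cer}
and of Edwards and Kirby \cite{EK}. From that theory we borrow the lifting of a mapping through
an immersion of a punctured manifold (Kirby \cite{Kir}), the use of hyperbolic scaling near the boundary
(Sullivan \cite{Sul}), and the alternation of pushes in two coordinate systems.
These constructions compose a mapping with its inverse, and in general such a composition has infinite energy.
We insert a generic translation between the factors, as in \cite{CD}. This makes the energy finite,
but raises it to a power, and infinitely many such steps are needed. The new point is that the steps can
be carried out in nested balls which shrink much faster than the energy grows.

Section~\ref{sec:prelim} collects properties of mappings with finite energy.
Section~\ref{sec:cut} proves Theorem~\ref{thm:cut}, and Section~\ref{sec:el} applies it to elasticity.
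Two examples are given in Section~\ref{sec:ex}. The appendix constructs the immersion that we use.

\section{Mappings with finite energy}\label{sec:prelim}

Unless stated otherwise, constants $c$, $C$ depend only on $n$ and $\Phi$.
We write $\Id$ for the unit matrix, $B$ for the unit ball and $\nu=1-n/p$.
In Sections \ref{sec:prelim} and \ref{sec:cut} matrices carry the operator norm.
Averaging $\Phi$ over rotations on both sides changes it by a bounded factor.
So we may assume that $\Phi$ is invariant under rotations, and then $\Phi(Du)$ makes sense
for mappings between oriented Riemannian manifolds. By \eqref{G},
\begin{equation}\label{det}
 (\det F)^{1-p/n}\le|F^{-1}|^p\det F\le C\Phi(F).
\end{equation}

For a bounded open set $U$, let $\F(U)$ be the class of continuous mappings $u\in W^1_{p,\rm loc}(U)$ with
$J(x,u)>0$ a.e.\ and
\[
 \E(u,U)=\int_U\Phi(Du)\,dx<\infty .
\]
We say that they have {\it finite energy}. By Morrey's inequality they are locally H\"older continuous with exponent $\nu$.
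Two elementary facts will be used without comment. A point is removable for continuous mappings of finite energy.
A mapping $u$ of finite energy on $U$ with $|u(x)-x|\to0$ as $x\to\partial U$ keeps
this property when extended by the identity to a larger bounded set.

The deviation from the identity is measured by
\[
 \Psi(F)=\Phi(F)\min\{1,|F-\Id|^2\}.
\]
Clearly $c(|F-\Id|^2+|F-\Id|^p)\le\Psi(F)\le\Phi(F)\le C(1+\Psi(F))$.

\begin{lemma}\label{lem:point}
Let $F,A,A'\in\M$ and $|A'||A^{-1}|+|A||A'^{-1}|\le R$. Then
\[
 \Phi(A'FA^{-1})\le CR^C\Phi(F).
\]
If also $|A'A^{-1}-\Id|\le Rd$ with $0\le d\le1$, then
\[
 \Psi(A'FA^{-1})\le CR^C\bigl(\Psi(F)+d^2\bigr).
\]
\end{lemma}

\begin{proof}
By the polar decomposition, every $H\in\M$ is a product of at most $C\log(|H|+|H^{-1}|)$ matrices from a fixed compact subset of $\M$.
Hence $\Phi(H)\le C(|H|+|H^{-1}|)^C$. Multiplying $A$ and $A'$ by the same number, assume that $|A|=1$.
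Then $A'$, $A'^{-1}$ and $A^{-1}$ have norms at most $R^2$, and the first estimate follows from \eqref{G}.
For the second, combine it with $|A'FA^{-1}-\Id|\le R(|F-\Id|+d)$ and $\Phi\le C(1+\Psi)$.
\end{proof}

The next lemma is essentially contained in \cite{Ball81}.

\begin{lemma}\label{lem:inv}
Let $u\in\F(U)$ be continuous on $\overline U$, and let $D$ be an open set disjoint from $u(\partial U)$.
\begin{enumerate}
\item If $\deg(u,U,\cdot)=0$ on $D$, then $u^{-1}(D)$ is empty.
\item If $\deg(u,U,\cdot)=1$ on $D$, then $u\colon u^{-1}(D)\to D$ is a homeomorphism. Its inverse $g$ belongs to
$\F(D)$, and $\E(g,D)\le C\E(u,U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $p>n$ and $J(x,u)>0$ a.e., the change of variables formula holds, and the degree at almost
every point of $D$ is the number of its preimages \cite{FG}. In particular, null sets have null preimages.
In the first case the open set $u^{-1}(D)$ is therefore null, and so empty.

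In the second case almost every $y\in D$ has a single preimage $g(y)$. For $X\in C_0^\infty(D;\R^n)$ the Piola identity gives
\begin{align*}
 \int_D g\operatorname{div}X\,dy&=\int_U x\,(\operatorname{div}X)(u)\,J(x,u)\,dx\\
 &=-\int_U\Adj Du\;X(u)\,dx=-\int_D (Du(g))^{-1}X\,dy .
\end{align*}
Thus $Dg=(Du(g))^{-1}$, and $\E(g,D)\le C\E(u,U)$ by \eqref{G}. So $g$ has a continuous representative.
The identities $g\circ u=\id$ on $u^{-1}(D)$ and $u\circ g=\id$ on $D$ hold a.e., and hence everywhere.
\end{proof}

The following averaging argument goes back to \cite{CD}.

\begin{lemma}\label{lem:comp}
Let $f\in\F(V)$ and $g\in\F(U)$. Let $\lambda\colon\R^n\to[\lambda_*,1]$, $\lambda_*>0$, be Lipschitz with constant
at most $1/(2\delta)$. Put $\tau_a(y)=y+\lambda(y)a$, and suppose that $\tau_a(g(U))\subset V$ for $|a|<\delta$.
Then for almost every such $a$ the mapping $f\circ\tau_a\circ g$ belongs to $\F(U)$ and obeys the chain rule. Moreover,
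\[
 \mean_{|a|<\delta}\E(f\circ\tau_a\circ g,U)\le C(\lambda_*\delta)^{-n}\,\E(f,V)\,\E(g,U).
\]
\end{lemma}

\begin{proof}
We have $|D\tau_a-\Id|\le1/2$, so $g_a=\tau_a\circ g$ satisfies $\Phi(Dg_a)\le C\Phi(Dg)$ a.e.
For fixed $x$ the mapping $a\mapsto g_a(x)$ is affine, with Jacobian at least $\lambda_*^n$. Hence, for Borel functions $H\ge0$,
\[
 \mean_{|a|<\delta}\int_U H(g_a)\,\Phi(Dg_a)\,dx\le C(\lambda_*\delta)^{-n}\,\E(g,U)\int_V H\,dy .
\]
Take smooth $f_k\to f$, converging locally uniformly and with $\sum_k\int_V|Df_k-Df|^p<\infty$.
The choice $H=\sum_k|Df_k-Df|^p$ shows that $D(f_k\circ g_a)\to Df(g_a)Dg_a$ in $L_p$ for almost every $a$.
The choice $H=\Phi(Df)$, with $H=\infty$ where $Df\notin\M$, gives the remaining assertions.
\end{proof}

Finally, we need a mapping which wraps the Whitney cubes of an open set, apart from a hole in each,
over a thin layer around its boundary. It is constructed in Appendix~\ref{app}.

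\begin{lemma}\label{lem:imm}
There are $C_1\ge1$ and $r_0\in(0,1/100)$, depending only on $n$, with the following property.
Let $G\subset\R^n$ be open, $\partial G\ne\emptyset$, and $h>0$. Then $G$ is tiled by closed cubes $Q$ with
centres $x_Q$ and sides $\ell_Q\le\min\{h,\dist(Q,\partial G)\}$, and the sides of touching cubes differ
at most by a factor $4$. Some of the cubes, called boundary cubes, are given a hole $B_Q=\overline B(x_Q,\ell_Q/8)$.
There is a smooth mapping $\pi\colon G\to\R^n$ such that{\rm:}
\begin{enumerate}
\item the boundary cubes lie within $C_1h$ of $\partial G$, $\pi=\id$ on all other cubes, and $|\pi-\id|\le C_1h$;
\item if $x\in Q$ is not in the interior of a hole, then the restriction $\pi_x$ of $\pi$ to $B(x,r_0\ell_Q)$ is an
orientation-preserving diffeomorphism. It multiplies distances by a factor between $h/(C_1\ell_Q)$ and $C_1h/\ell_Q$, and
$|D^2\pi_x|\le C_1h/\ell_Q^2$.
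\end{enumerate}
\end{lemma}

If $|y-\pi(x)|<r_0h/(10C_1)$, the point $\pi_x^{-1}(y)$ is defined and lies within $r_0\ell_Q/10$ of $x$.
It does not depend on the choice of $Q\ni x$, and it does not change under small changes of $x$.

\section{Changing the boundary values}\label{sec:cut}

\begin{theorem}\label{thm:cut}
Let $G\subset\R^n$ be an open set with nonempty compact boundary, let $h>0$, and put
\[
 U_h=\{x:\dist(x,\partial G)<C_0h\},\qquad C_0=10C_1 .
\]
For every $M$ there is $\varepsilon=\varepsilon(n,\Phi,M,h)>0$ with the following property.
If $u\in\F(U_h)$, $\E(u,U_h)\le M$ and $|u-\id|\le\varepsilon$, then there is $v\in\F(U_h)$ such that
\[
 v=\id\ \text{ outside }G,\qquad v=u\ \text{ on }\{x\in G:\dist(x,\partial G)>C_1h\},
\]
and
\begin{equation}\label{cut}
 \int_{U_h}\Psi(Dv)\,dx\le C\int_{U_h}\Bigl(\Psi(Du)+\frac{|u(x)-x|^2}{h^2}\Bigr)dx .
\end{equation}
The constant $C$ depends only on $n$ and $\Phi$.
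\end{theorem}

Away from the holes, $v$ will be the lift of $u$ through $\pi$. The work lies in filling the holes.
We regard the collar of a hole as a long cylinder, continue the mapping to an infinite cylinder, and
then contract the end of the cylinder to a point.

Let $Z=S^{n-1}\times\R$, with the product metric and height function $t$. Write $S_i=\{t=i\}$, $Z[a,b]=\{a\le t\le b\}$,
and similarly $Z(a,b)$. For a small $\kappa>0$ take a smooth function $\rho$ on $(0,\infty)$ with $\rho'<0$ and
\[
 \rho(t)=1+1/t\ \text{ for }t\le2,\qquad \rho(t)=\exp(-e^{\kappa t})\ \text{ for }t\ge3 .
\]
Put
\[
 X(\theta,t)=(1+1/t)\theta,\qquad Y(\theta,t)=\rho(t)\theta,\qquad \Theta=Y\circ X^{-1}.
\]
Thus $\Theta$ is a diffeomorphism of $\{|x|>1\}$ onto $\R^n\setminus\{0\}$, equal to the identity for $|x|\ge3/2$.
If $|x|=1+s$ with $0<s<1$, then
\begin{equation}\label{quarter}
 |x'-x|\le s^2/10\quad\text{implies}\quad|t(X^{-1}x')-t(X^{-1}x)|\le1/4 .
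\end{equation}

\begin{lemma}\label{lem:collapse}
The number $\kappa=\kappa(n,\Phi)$ can be fixed so that the following inequalities hold at points of differentiability with positive Jacobian.
\begin{enumerate}
\item If $q$ maps a part of $Z$ to $Z$, $t(z)\ge5$ and $|t(q(z))-t(z)|\le2$, then
\[
 \Phi\bigl(D(YqY^{-1})(Yz)\bigr)\,|J(z,Y)|\le C\exp(-e^{\kappa t(z)})\,\Phi(Dq(z)).
\]
\item If $|x|=1+s$, $0<s<1$ and $|w(x)-x|\le s^2/10$, then
\[
 \Psi\bigl(D(\Theta w\Theta^{-1})(\Theta x)\bigr)J(x,\Theta)\le
 C\exp(-e^{\kappa/s})\bigl(\Psi(Dw(x))+|w(x)-x|^2\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t=t(z)$ in the first case and $t=1/s$ in the second. Bounded values of $t$ affect only the constant, so let $t\ge5$.
At height $t$, the singular values of $DY$ and $D\Theta$ differ from $\rho(t)$ by factors which are bounded
above and below by constants times powers of $t$ and $e^{\kappa t}$. The same upper bound holds for $|D^2\Theta|$.
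All these factors are at most $C_\kappa\exp(\kappa e^{\kappa t})$.
If $|t'-t|\le2$ and $\kappa$ is small, then $\rho(t')/\rho(t)$ and its reciprocal are at most $\exp(3\kappa e^{\kappa t})$.

Apply Lemma~\ref{lem:point} with $A=DY(z)$, $A'=DY(q(z))$ in the first case, and with
$A=D\Theta(x)$, $A'=D\Theta(w(x))$, $d=|w(x)-x|$ in the second. By \eqref{quarter} we may take
$R=C_\kappa\exp(6\kappa e^{\kappa t})$. The Jacobians are at most $C_\kappa\exp((\kappa-n)e^{\kappa t})$.
The exponent in Lemma~\ref{lem:point} does not depend on $\kappa$, and $n\ge2$. So any sufficiently small $\kappa$ will do.
\end{proof}

Let $m\ge2$ be an integer, to be chosen later, and put $L=2m+10$.
In the next two lemmas $K$ denotes constants depending on $n$, $\Phi$ and $m$, and $N$ denotes exponents depending
{\it only on $n$ and $p$}. We identify $Z$ with $\R^n\setminus\{0\}$ by $(\theta,t)\mapsto e^{-t}\theta$.
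On the bounded ranges of $t$ that occur, this changes energies and distances by factors at most $K$.

\begin{definition}
A continuous mapping $w\colon Z[0,L]\to Z$ of finite energy is {\it graded} if $w|_{S_0}$ is homotopic to the inclusion and
\[
 |t\circ w-i|\le1/4\quad\text{on }S_i,\qquad i=0,1,\dots,L .
\]
\end{definition}

Let $w$ be graded, with energy at most $M\ge2$. By the first part of Lemma~\ref{lem:inv},
\begin{equation}\label{order}
 w(Z[i,j])\subset Z[i-\tfrac14,j+\tfrac14]\qquad\text{for integers }0\le i<j\le L .
\end{equation}
By the second part, $w$ has an inverse $g$ on $Z(\frac14,L-\frac14)$, with energy at most $KM$.
Both $w$ on $Z[0,L]$ and $g$ on $Z[1,L-1]$ are $\nu$-H\"older with constant $KM$.
By \eqref{order}, $g$ maps $Z[m+\frac13,L-\frac32]$ into $Z[m,L-1]$.

For a small generic vector $a$, the mapping $w\circ(g+a)$ has finite energy and is close to the identity.
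We first join it to the identity.

\begin{lemma}\label{lem:switch}
If $0<\delta\le M^{-N}/K$, then for almost every $a$ with $|a|<\delta$ there is a mapping $\alpha_a\colon Z(0,m+1)\to Z$ of finite energy such that
\[
 \alpha_a=\id\ \text{ for }t\le m+\tfrac12,\qquad \alpha_a=w\circ(g+a)\ \text{ for }t\ge m+\tfrac23 .
\]
The mean value of its energy over $|a|<\delta$ is at most $K(M/\delta)^N$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:imm} to the ball $G=\{t>m+\frac12\}\cup\{0\}$. Take $h=h(n,m)$ so small that the $10C_1h$-neighbourhood of $\partial G$
lies in $Z(m+\frac13,m+\frac23)$. We work in the part of $G$ where $t<m+1$, and put $\gamma=g\circ\pi$.
Let $x\in Q$ lie outside the holes, and write $\ell=\ell_Q$. The H\"older continuity of $w$ gives
\begin{equation}\label{sep}
 |\gamma(x')-\gamma(x'')|\ge\Bigl(\frac{|x'-x''|}{KM\ell}\Bigr)^{1/\nu},\qquad x',x''\in B(x,r_0\ell).
\end{equation}

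In a collar $2B_Q\setminus B_Q$ let $s\in(0,1]$ be the distance to $B_Q$ divided by the radius of $B_Q$.
Put $\lambda_0=s^{2/\nu}$ in the collars, $\lambda_0=0$ in the holes, and $\lambda_0=1$ elsewhere. Outside the holes define
\[
 \lambda(x)=\inf\bigl\{\lambda_0(x')+\Lambda|\gamma(x)-\gamma(x')|:\ |x'-x|<r_0\ell\bigr\},\qquad\Lambda=(K'M)^{1/\nu}.
\]
By \eqref{sep}, for a large constant $K'$ only the points with $|x'-x|<r_0\ell/100$ affect the infimum.
It follows that $\lambda=1$ for $t\ge m+\frac23$, and that
\[
 |\lambda(x)-\lambda(x')|\le\Lambda|\gamma(x)-\gamma(x')|\qquad\text{for }|x-x'|<r_0\ell/10 .
\]
We also have $c\lambda_0\le\lambda\le\lambda_0$. Indeed, either $|x'-x|$ is at most half the distance from $x$ to the holes,
and then $\lambda_0(x')\ge c\lambda_0(x)$, or else $\Lambda|\gamma(x)-\gamma(x')|\ge c\lambda_0(x)$ by \eqref{sep}.

Outside the holes set
\[
 \alpha^\circ(x)=\pi_x^{-1}\bigl(w(\gamma(x)+\lambda(x)a)\bigr).
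\]
The argument of $\pi_x^{-1}$ lies within $KM(\delta\lambda_0(x))^\nu$ of $w(\gamma(x))=\pi(x)$.
So for $\delta\le M^{-N}/K$ the mapping $\alpha^\circ$ is well defined and continuous, and $\delta\Lambda\le1/2$.
Moreover, in each collar, rescaled so that the hole is the unit ball, $|\alpha^\circ(x)-x|\le s^2/10$.

Let $Q_j$, $j\ge1$, be $Q$ with the hole and the part $\{s\le1/(j+1)\}$ of the collar removed, if $Q$ has a hole.
Cover $Q_j$ by a bounded number of balls of radius $r_0\ell/20$ centred in $Q_j$, and rescale so that $\ell=1$.
In such a ball with centre $x$, and outside the removed parts,
\[
 \alpha^\circ=(\pi_x^{-1}\circ w)\circ\tau_a\circ\gamma,\qquad\tau_a(y)=y+\tilde\lambda(y)a .
\]
Here $\tilde\lambda$ is a $\Lambda$-Lipschitz extension of $\lambda\circ\gamma^{-1}$ with values in $[cj^{-2/\nu},1]$.
The first and last factors have energy at most $KM$. By Lemma~\ref{lem:comp}, for almost every $a$
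the mapping $\alpha^\circ$ has finite energy near every $Q_j$, and
\begin{equation}\label{Qj}
 \mean_{|a|<\delta}\E(\alpha^\circ,Q_j)\le K\ell_Q^n\,M^2\,(j^{2/\nu}/\delta)^n .
\end{equation}

In each ball $2B_Q$, rescaled as above, replace $\alpha^\circ$ by $\Theta\alpha^\circ\Theta^{-1}$. This does not change the mapping
near $\partial(2B_Q)$. By \eqref{quarter} the new mapping extends continuously to the centre.
Call the result $\alpha_a$. By the second part of Lemma~\ref{lem:collapse},
\[
 \E(\alpha_a,Q)\le C\ell_Q^n+C\sum_{j\ge1}\exp(-e^{\kappa j})\,\E(\alpha^\circ,Q_j).
\]
Insert \eqref{Qj} and sum over $Q$ to obtain the energy bound.
Finally, $|\alpha_a(x)-x|\le C\ell_Q\le C\dist(x,\partial G)$ on $Q$, so we may extend $\alpha_a$ by the identity outside $G$.
\end{proof}

The next lemma lengthens a graded mapping. The graded part is used twice, once in the coordinates of the domain and once
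in those of the target.

\begin{lemma}\label{lem:double}
There is a continuous mapping $w'\colon Z[0,L+m]\to Z$ with energy at most $KM^N$ such that $w'=w$ on $Z[0,m]$ and
\[
 |t\circ w'-i|\le1/4\quad\text{on }S_i,\qquad i=0,1,\dots,L+m .
\]
\end{lemma}

\begin{proof}
An increasing diffeomorphism of $\R$ acts on $Z$ through the height, and we denote the action by the same letter.
Choose, depending only on $m$:
\begin{itemize}
\item points $s_{m+4}<\dots<s_{L-5}$ in $(m+3,m+4)$;
\item a diffeomorphism $\sigma$ supported in $(m+3,L-4)$ with $\sigma(s_i)=i$;
\item a diffeomorphism $\beta$ which is the identity for $t\le m+5$ and maps $[m+\frac{11}2,L+1]$ into $(L-3,L-2)$.
\end{itemize}
Put $\alpha=w\circ\sigma\circ g$. By \eqref{order}, $\alpha$ is the identity on $Z[L-3,L-2]$ and on $Z[m,m+2]$;
extend it by the identity for $t<m$.
Let $I_i=[i-\frac14,i+\frac14]$. By \eqref{order}, the height of $\alpha\circ\beta\circ w$ lies
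\begin{itemize}
\item in $I_i$ on $S_i$ for $0\le i\le m+3$, since there $\alpha\circ\beta\circ w=w$;
\item in $I_i$ on $\{t=s_i\}$ for $m+4\le i\le L-5$, since there $\alpha\circ\beta\circ w=w\circ\sigma$;
\item in $\beta(I_i)$ on $S_i$ for $m+6\le i\le L$, since there $\alpha\circ\beta\circ w=\beta\circ w$.
\end{itemize}
The levels in this list increase, and so do the intervals, which are disjoint. Their number is
\[
 (m+4)+(L-m-8)+(L-m-5)=L+m+1 .
\]
Number them by $k=0,\dots,L+m$. Let $\xi\colon[0,L+m]\to[0,L]$ be a diffeomorphism which is the identity on $[0,m+1]$ and sends
$k$ to the $k$th level. Let $\eta$ be a diffeomorphism of $\R$ which is the identity for $t\le m+\frac13$ and, for $k>m$, maps
a neighbourhood of the $k$th interval into $I_k$. All these choices depend only on $m$.

It remains to replace $\alpha\circ\beta\circ w$ by a nearby mapping of finite energy.
Extend the mapping $\alpha_a$ of Lemma~\ref{lem:switch} to $\{t<L-\frac32\}$, by the identity for $t\le0$ and by
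\[
 \alpha_a=w\circ\sigma\circ(g+a)\qquad\text{for }t\ge m+\tfrac23 .
\]
The two definitions agree for $m+\frac23\le t<m+1$, where $g$ has height at most $m+2$.
Let $\chi$ be a smooth function of $t$ which vanishes for $t\le m+\frac13$ and equals $1$ for $t\ge m+\frac25$. Put
$\tau_b(y)=y+\chi(y)b$ and
\[
 w'=\eta\circ\alpha_a\circ\tau_b\circ\beta\circ w\circ\xi,\qquad|a|,|b|<\delta .
\]
On $Z[0,m]$ every factor except $w$ acts trivially, so $w'=w$ there.
On $Z[m+\frac34,L-2]$, H\"older continuity gives $|\alpha_a\circ\tau_b-\alpha|\le KM^2\delta^{\nu^2}$.
Thus for a suitable $\delta=M^{-N}/K$ the required inequalities hold on all spheres $S_k$.

By Lemmas \ref{lem:switch} and \ref{lem:comp} we can choose $a$ so that $\alpha_a$ has energy at most $K(M/\delta)^N$ on $Z(0,L-\frac32)$.
Where $\beta\circ w\circ\xi$ has height greater than $m+\frac25$, the mapping $\tau_b$ acts as a translation, and we choose $b$
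by Lemma~\ref{lem:comp}. Where this height is less than $m+\frac9{20}$, the factor $\alpha_a$ acts trivially
and $w$ is composed only with smooth mappings. Hence $w'$ has energy at most $KM^N$.
\end{proof}

Let $N\ge2$ be the exponent in Lemma~\ref{lem:double}. Since it does not depend on $m$, we can now fix $m$ so that
\begin{equation}\label{m}
 e^{\kappa m}\ge2N .
\end{equation}
From here on the constant $K\ge1$ of that lemma depends only on $n$ and $\Phi$.

\begin{lemma}[Filling a hole]\label{lem:fill}
Let $H=\{1<|x|<2\}$. For every $M$ there is $\varepsilon_0>0$ with the following property.
If $w\in\F(H)$, $\E(w,H)\le M$ and $|w-\id|\le\varepsilon_0$, then there is $\tilde w\in\F(2B)$, with values in $3B$, such that
$\tilde w=w$ for $|x|\ge7/4$ and
\[
 \int_{2B}\Psi(D\tilde w)\,dx\le C\int_H\bigl(\Psi(Dw)+|w(x)-x|^2\bigr)dx .
\]
The constant $C$ does not depend on $M$.
\end{lemma}

\begin{proof}
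Let $\varepsilon=\sup_H|w-\id|$; we may assume that $\varepsilon>0$. Let $T$ be the integer part of $\varepsilon^{-1/3}$.
If $\varepsilon$ is small, then $|w(x)-x|\le s^2/10$ whenever $s=|x|-1\ge1/(T+L)$.
By \eqref{quarter}, the restriction of $q=X^{-1}\circ w\circ X$ to $Z[T,T+L]$ is graded, after a shift of the height by $T$.
By Lemma~\ref{lem:point} its energy is at most $M_0=CT^CM$, and we may assume that $M_0\ge2$.

Apply Lemma~\ref{lem:double} to this restriction. The new mapping is unchanged on $Z[T,T+m]$, and is graded
on $Z[T+m,T+m+L]$ after a shift. Apply the lemma to that part, and so on. At each step $M_{j+1}=KM_j^N$, so that $KM_j\le(KM_0)^{N^j}$.
We obtain a continuous mapping $q$ on $\{t>1\}$ which agrees with $X^{-1}\circ w\circ X$ for $t\le T+m$ and satisfies
\[
 |t\circ q-t|\le2,\qquad\E\bigl(q,Z(T+jm,T+jm+m)\bigr)\le(KM_0)^{N^j},\quad j\ge0 .
\]

Put $\tilde w=Y\circ q\circ Y^{-1}$ and $\tilde w(0)=0$. This mapping is continuous, and $\tilde w=w$ for $|x|\ge7/4$.
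On $Y(\{1<t<T\})$ it equals $\Theta w\Theta^{-1}$, and the second part of Lemma~\ref{lem:collapse} gives the required bound for that region.
If $\varepsilon$ is small in terms of $M$, then $\log(KM_0)\le\frac12e^{\kappa T}$. So by the first part of Lemma~\ref{lem:collapse} and \eqref{m},
the energy of $\tilde w$ on $Y(\{t>T\})$ is at most
\[
 C\sum_{j\ge0}\exp\bigl(-(2N)^je^{\kappa T}+N^j\log(KM_0)\bigr)\le C\exp\bigl(-\tfrac12e^{\kappa T}\bigr).
\]
On the other hand, $w$ is $\nu$-H\"older on $H$ with a constant depending on $M$, whence
\[
 \int_H|w(x)-x|^2\,dx\ge c(M)\,\varepsilon^{2+n/\nu}.
\]
For small $\varepsilon$ this exceeds the preceding bound. Since $\Psi\le\Phi$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Apply Lemma~\ref{lem:imm} to $G$ and $h$. If $\varepsilon/h$ is small, the formula
\[
 \hat u(x)=\pi_x^{-1}\bigl(u(\pi(x))\bigr)
\]
defines a continuous mapping on $G\cap U_h$ outside the holes. It is locally the conjugate of $u$ by a diffeomorphism,
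and it equals $u$ at distance greater than $C_1h$ from $\partial G$.
Put $k=\Psi(Du)+h^{-2}|u-\id|^2$. On a cube $Q$ we have $|\hat u(x)-x|\le C\ell_Q|u(\pi(x))-\pi(x)|/h$.
Lemma~\ref{lem:point}, with $A=D\pi(x)^{-1}$ and $A'=D\pi(\hat u(x))^{-1}$, gives
\[
 \Psi(D\hat u)+\ell_Q^{-2}|\hat u-\id|^2\le C\,k\circ\pi .
\]
Cover $Q\setminus B_Q$ by a bounded number of the balls from Lemma~\ref{lem:imm} and change variables in each.
For a boundary cube this yields
\begin{equation}\label{cube}
 \int_{Q\setminus B_Q}\bigl(\Psi(D\hat u)+\ell_Q^{-2}|\hat u-\id|^2\bigr)dx\le C\Bigl(\frac{\ell_Q}h\Bigr)^n\int_{B(x_Q,3C_1h)}k\,dx .
\end{equation}

Rescale $2B_Q$ to $2B$. In the collar, the rescaled $\hat u$ has displacement at most $C\varepsilon/h$ and energy at most $C(1+Mh^{-n})$.
These bounds do not depend on $Q$. So for small $\varepsilon$ Lemma~\ref{lem:fill} fills all the holes.
We obtain a mapping $v$ on $G\cap U_h$ for which $\int_Q\Psi(Dv)$ is bounded by a constant times the right-hand side of \eqref{cube}.
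The cubes whose centres lie within $3C_1h$ of a given point have total volume at most $Ch^n$.
Summation over the boundary cubes therefore gives \eqref{cut}; on the other cubes $v=u$.
Since $|v(x)-x|\le C\ell_Q\le C\dist(x,\partial G)$ on $Q$, we can extend $v$ by the identity outside $G$.
\end{proof}

\section{Elasticity}\label{sec:el}

Throughout this section $\Omega$ is a bounded domain with Lipschitz boundary, and $W$ is a continuous function satisfying \eqref{growth}.
Constants may also depend on $W$. The mappings with $I(\varphi)<\infty$ are exactly those of $\F(\Omega)$.

\subsection{Quasiconvexity}

Let $\T$ be the set of all $v\in\F(B)$ with $v=\id$ on $\partial B$. By Lemma~\ref{lem:inv} they take values in $\overline B$.
For $A\in\M$ put
\[
 W^{\qc}(A)=\inf_{v\in\T}\ \mean_B W(A\,Dv).
\]
By dominated convergence each of these mean values is continuous in $A$, so $W^{\qc}$ is a Borel function. Clearly $-C\le W^{\qc}\le W$.

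\begin{definition}
The function $W$ is {\it quasiconvex} if $W^{\qc}=W$. It is {\it strongly quasiconvex} if for each compact set $\K\subset\M$ there is $c_\K>0$ such that
\begin{equation}\label{sqc}
 \int_B\bigl(W(A\,Dv)-W(A)\bigr)dx\ge c_\K\int_B\Psi(Dv)\,dx,\qquad A\in\K,\ v\in\T .
\end{equation}
\end{definition}

Inequality \eqref{sqc} is the analogue, for the growth $\Phi$, of the condition in \cite{Ev}.

Let $\varphi\in\F(\Omega)$. We call $x_0$ a {\it good point} if it is a Lebesgue point of $D\varphi$ and of $\Phi(D\varphi)$, and $D\varphi(x_0)\in\M$.
Almost every point is good. At a good point, for every continuous function $f$ with $|f|\le C\Phi$, Vitali's convergence theorem gives
\begin{equation}\label{leb}
 \mean_{B(x_0,r)}|f(D\varphi)-f(D\varphi(x_0))|\to0\qquad\text{as }r\to0 .
\end{equation}

\subsection{Existence theorem}

\begin{theorem}\label{thm:relax}
\begin{enumerate}
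\item If $\varphi_k\to\varphi$ weakly in $W^1_p(\Omega)$ and $\sup_kI(\varphi_k)<\infty$, then $J(x,\varphi)>0$ a.e.\ and
\[
 \int_\Omega W^{\qc}(D\varphi)\,dx\le\varliminf_{k\to\infty}I(\varphi_k).
\]
\item For every $\varphi\in\F(\Omega)$ there are $\varphi_k\in\F(\Omega)$, equal to $\varphi$ near $\partial\Omega$, such that
$\varphi_k\to\varphi$ weakly in $W^1_p(\Omega)$ and $I(\varphi_k)\to\int_\Omega W^{\qc}(D\varphi)\,dx$.
\end{enumerate}
In particular, $I$ is sequentially weakly lower semicontinuous on $W^1_p(\Omega)$ if and only if $W$ is quasiconvex.
\end{theorem}

\begin{proof}
Adding a constant, assume that $W\ge c\Phi$.

1. The Jacobians converge weakly in $L_{p/n}$. The function $\tau\mapsto\tau^{1-p/n}$, extended by $\infty$ for $\tau\le0$,
is convex and lower semicontinuous. By \eqref{det} it follows that $J(x,\varphi)>0$ a.e.

We use the blow-up method of \cite{FM}. Pass to a subsequence along which the lower limit is attained and
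$W(D\varphi_k)\,dx$ converges weakly to a measure $\mu$ in $\Omega$. At almost every $x_0$ the mapping $\varphi$ is differentiable,
$A=D\varphi(x_0)\in\M$, and $\mu$ has a finite density $\varrho$. It suffices to show that $W^{\qc}(A)\le\varrho$.

Take $G=B$ and a small $h$ in Theorem~\ref{thm:cut}. The mappings $\varphi_k$ converge uniformly.
Hence we can choose $r_j\to0$, and then $k_j$, so that
\[
 u_j(x)=r_j^{-1}A^{-1}\bigl(\varphi_{k_j}(x_0+r_jx)-\varphi(x_0)\bigr)
\]
tends to the identity uniformly on $2B$, and
\[
 \varlimsup_{j\to\infty}\int_V W(A\,Du_j)\,dx\le\varrho|V|\qquad\text{for }V=B\text{ and }V=U_h .
\]
For large $j$, Theorem~\ref{thm:cut} gives $v_j\in\T$ equal to $u_j$ on $B\setminus U_h$. By \eqref{cut} and \eqref{G},
\begin{align*}
 W^{\qc}(A)|B|&\le\int_BW(A\,Du_j)\,dx+C_A\int_{U_h}\Phi(Dv_j)\,dx\\
 &\le\varrho|B|+C_A(1+\varrho)h+o(1),
\end{align*}
where $C_A$ does not depend on $h$. Let $j\to\infty$ and then $h\to0$.

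2. We follow \cite{CD}. Fix $\eta>0$. Let $x_0$ be a good point which is also a Lebesgue point of $W^{\qc}(D\varphi)$, and put $A=D\varphi(x_0)$.
Choose $v\in\T$ with $\mean_BW(A\,Dv)<W^{\qc}(A)+\eta$. Apply \eqref{leb} to $f(F)=W(F\,Dv(z))$ for each fixed $z$.
By dominated convergence, with majorant $C_A\Phi(Dv(z))$,
\[
 \mean_{x_1\in B(x_0,r)}\ \mean_{z\in B}W\bigl(D\varphi(x_1+rv(z))\,Dv(z)\bigr)\to\mean_BW(A\,Dv)\qquad\text{as }r\to0 .
\]
By Lemma~\ref{lem:comp}, for all small $r$ there is therefore a ball $B'=B(x_1,r)\ni x_0$ on which the mapping
$\varphi'(x_1+rz)=\varphi(x_1+rv(z))$ has finite energy and
\[
 \int_{B'}W(D\varphi')\,dx\le\int_{B'}\bigl(W^{\qc}(D\varphi)+2\eta\bigr)dx .
\]
Note that $\varphi'=\varphi$ on $\partial B'$. By Vitali's covering theorem, choose finitely many such balls of radius less than $\eta$,
with disjoint closures in $\Omega$, so that the integral of $W(D\varphi)$ over the rest of $\Omega$ is less than $\eta$.
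Replace $\varphi$ by $\varphi'$ in each of them. As $\eta\to0$, the resulting mappings converge uniformly to $\varphi$,
and the upper limit of their energies is at most $\int_\Omega W^{\qc}(D\varphi)\,dx$. The first part gives the opposite inequality.

If $W$ is quasiconvex, the first part is lower semicontinuity. The converse follows from the second part, applied to affine mappings.
\end{proof}

Given $\overline\varphi\in\F(\Omega)$, define the class of admissible deformations
\[
 \A(\overline\varphi)=\{\varphi\in W^1_1(\Omega):\ I(\varphi)<\infty,\ J(x,\varphi)>0\text{ a.e.},\
 \varphi|_{\partial\Omega}=\overline\varphi|_{\partial\Omega}\}.
\]

\begin{corollary}[Existence theorem]\label{cor:exist}
If $W$ is quasiconvex, then $I$ attains its infimum on $\A(\overline\varphi)$.
If $\overline\varphi$ is a homeomorphism of $\overline\Omega$ onto the closure of a domain $\Omega'$ with Lipschitz boundary,
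then every minimizer is a homeomorphism of $\Omega$ onto $\Omega'$.
\end{corollary}

\begin{proof}
A minimizing sequence is bounded in $W^1_p(\Omega)$, and traces pass to weak limits. So Theorem~\ref{thm:relax} gives a minimizer.
By \eqref{det} it satisfies \eqref{ball} with $\sigma=p$, and the theorem of Ball quoted in the introduction applies.
\end{proof}

\begin{remark}
The constraint on the inner distortion used in \cite{MV},
\[
 \int_\Omega\bigl(|\Adj D\varphi|^n/J(x,\varphi)^{n-1}\bigr)^s\,dx\le M^s,\qquad s\ge1,
\]
has a polyconvex integrand. It passes to weak limits, so it may be added to $\A(\overline\varphi)$ in Corollary~\ref{cor:exist},
provided that the class remains nonempty.
\end{remark}

\subsection{Partial regularity}

We call $\varphi\in\F(\Omega)$ a {\it minimizer} if $I(\varphi)\le I(\varphi')$ whenever $\varphi'\in\F(\Omega)$ agrees with
$\varphi$ outside a compact subset of $\Omega$.

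\begin{theorem}\label{thm:reg}
Let $W\in C^2(\M)$ be strongly quasiconvex, and let $\varphi$ be a minimizer. There is an open set $\Omega_0\subset\Omega$
with $|\Omega\setminus\Omega_0|=0$ such that $\varphi\in C^{1,\alpha}_{\rm loc}(\Omega_0)$ for all $\alpha<1$.
On $\Omega_0$ the Jacobian is positive and $\operatorname{div}DW(D\varphi)=0$ in the sense of distributions.
If $W\in C^\infty(\M)$, then $\varphi\in C^\infty(\Omega_0)$.
\end{theorem}

The proof follows the scheme of \cite{Ev}. Theorem~\ref{thm:cut} replaces the cut-off functions, and variations in the target
replace the Euler--Lagrange equations, which are not available in advance.

Fix a compact set $\K\subset\M$; constants may now depend on it. For $A\in\K$ put
\[
 W_A(F)=W(AF)-W(A)-DW(A):A(F-\Id).
\]
Then $|W_A|\le C\Psi$. The linear term is a null Lagrangian. So if $\varphi$ is a minimizer, then $A^{-1}\varphi$ and its translates and rescalings
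are minimizers for $W_A$. Also \eqref{sqc} says that $\int_BW_A(Dv)\ge c\int_B\Psi(Dv)$ for $v\in\T$.

\begin{lemma}[Caccioppoli inequality]\label{lem:cacc}
For every $\omega>0$ there is $\varepsilon>0$ with the following property. Let $A\in\K$, and let $u\in\F(B)$ be a minimizer for $W_A$ with
$\int_B\Psi(Du)\le1$ and $|u-\id|\le\varepsilon$. Then
\[
 \int_{B/2}\Psi(Du)\,dx\le C\int_B|u(x)-x|^2\,dx+\omega\int_B\Psi(Du)\,dx ,
\]
where $C$ does not depend on $\omega$.
\end{lemma}

\begin{proof}
Let $\frac12\le s<t<1$ and $S=tB\setminus sB$. Apply Theorem~\ref{thm:cut} with $h=(t-s)/(2C_0)$, first to the ball
$G=\frac{s+t}2B$ and then to its exterior. If $\varepsilon$ is small in terms of $t-s$, we obtain $v,v'\in\F(B)$ such that
\[
 v=u,\ v'=\id\ \text{ on }sB,\qquad v=\id,\ v'=u\ \text{ outside }tB .
\]
Both satisfy \eqref{cut} on $S$. Strong quasiconvexity and minimality give, respectively,
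\begin{gather*}
 c\int_{sB}\Psi(Du)\le\int_{tB}W_A(Dv)=\int_{sB}W_A(Du)+\int_SW_A(Dv),\\
 \int_{sB}W_A(Du)\le\int_SW_A(Dv')-\int_SW_A(Du).
\end{gather*}
Put $f(r)=\int_{rB}\Psi(Du)$ and $P=\int_B|u-\id|^2$. Since $|W_A|\le C\Psi$, we obtain
$f(s)\le C(f(t)-f(s))+C(t-s)^{-2}P$. That is,
\[
 f(s)\le\vartheta f(t)+(t-s)^{-2}P,\qquad\vartheta=\frac C{C+1}<1 .
\]
Choose $\tau\in(\sqrt\vartheta,1)$, and iterate this inequality along the radii $1-\tau^i/2$, $0\le i\le i_0$, where $\vartheta^{i_0}\le\omega$.
The coefficients of $P$ are bounded by a convergent geometric series. Only finitely many pairs of radii occur, so a single $\varepsilon$ suffices.
\end{proof}

For a minimizer $\varphi$ define the excess
\[
 E(x_0,r,A)=\mean_{B(x_0,r)}\Psi(A^{-1}D\varphi).
\]

\begin{lemma}\label{lem:decay}
There is $C_*$ such that for every $\theta\in(0,\frac18)$ there is $\varepsilon>0$ with the following property.
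If $B(x_0,r)\subset\Omega$, $A\in\K$ and $E=E(x_0,r,A)\le\varepsilon$, then for some $A'\in\M$
\[
 |A'-A|\le C_*E^{1/2},\qquad E(x_0,\theta r,A')\le C_*\theta^2E .
\]
\end{lemma}

\begin{proof}
Suppose that the assertion fails for some $\theta$ and for the constant $C_*$ determined below. After rescaling we obtain $A_k\to A$ in $\K$
and minimizers $u_k\in\F(B)$ for $W_{A_k}$ which violate it, with
\[
 \lambda_k^2=\mean_B\Psi(Du_k)\to0,\qquad\lambda_k>0,\qquad\mean_B(u_k-\id)=0 .
\]
Since $p>n$, we have $u_k\to\id$ uniformly. Along a subsequence, $v_k=(u_k-\id)/\lambda_k$ converges to some $v$, weakly in $W^1_2(B)$ and strongly in $L_2(B)$.
The norm of $v$ in $W^1_2(B)$ is at most $C$.

We claim that
\begin{equation}\label{lin}
 \int_BD^2W_A(\Id)[Dv,D\zeta]\,dx=0\qquad\text{for all }\zeta\in C_0^\infty(B;\R^n).
\end{equation}
Theorem~\ref{thm:relax}, applied to simple laminates, shows that $W$ is convex along rank-one segments in $\M$.
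If $H$ has rank one and $|H|=1$, then $\tau\mapsto W((\Id+\tau H)F)$ is thus convex on $[-\frac12,\frac12]$, and it is bounded there by $C\Phi(F)$.
Hence $|DW(F)F^T|\le C\Phi(F)$. It follows that the function $T_k(F)=DW_{A_k}(F)F^T$ satisfies $|T_k|\le C\Phi$.

For large $k$ the mappings $u_k+\tau\zeta(u_k)$ agree with $u_k$ near $\partial B$. The bound on $T_k$ allows us to differentiate their energy
at $\tau=0$ under the integral sign, and so
\[
 \int_BT_k(Du_k):D\zeta(u_k)\,dx=0 .
\]
As $W\in C^2$, for every $\eta>0$ we have, uniformly in $k$,
\[
 |T_k(F)-D^2W_{A_k}(\Id)(F-\Id)|\le\eta|F-\Id|+C_\eta\Psi(F).
\]
Dividing the preceding identity by $\lambda_k$ and letting $k\to\infty$ and $\eta\to0$, we obtain \eqref{lin}.

Testing \eqref{sqc} with $\id+\tau\zeta$ for small $\tau$ gives $\int D^2W_A(\Id)[D\zeta,D\zeta]\ge c\int|D\zeta|^2$.
So \eqref{lin} is an elliptic system with constant coefficients, and $|v|+|Dv|+|D^2v|\le C$ on $B/2$. Put
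\[
 H_k=\Id+\lambda_kDv(0),\qquad A_k'=A_kH_k,\qquad u_k'=H_k^{-1}\bigl(u_k-\lambda_kv(0)\bigr).
\]
Then $|A_k'-A_k|\le C\lambda_k$, and $u_k'$ is a minimizer for $W_{A_k'}$ which tends to the identity uniformly.
Lemma~\ref{lem:point} gives $\Psi(Du_k')\le C(\Psi(Du_k)+\lambda_k^2)$. The strong convergence of $v_k$ gives
\[
 \varlimsup_{k\to\infty}\lambda_k^{-2}\mean_{2\theta B}|u_k'-\id|^2\le C\mean_{2\theta B}|v(x)-v(0)-Dv(0)x|^2\le C\theta^4 .
\]
Apply Lemma~\ref{lem:cacc} on the ball $2\theta B$, rescaled to $B$, with $\omega=\theta^{n+2}$ and with a compact neighbourhood of $\K$ in place of $\K$.
For large $k$ it yields $\mean_{\theta B}\Psi(Du_k')\le C\theta^2\lambda_k^2$. All these constants are independent of $\theta$,
and we have a contradiction if $C_*$ exceeds them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Let $x_0$ be a good point, $A_0=D\varphi(x_0)$, and let $\K\subset\M$ be a compact neighbourhood of $A_0$.
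By \eqref{leb}, $E(x_0,r,A_0)\to0$ as $r\to0$. Given $\alpha<1$, choose $\theta$ with $C_*\theta^2\le\theta^{2\alpha}$.
For any $\varepsilon'>0$ there is $r$ such that $E(x,r,A_0)<\varepsilon'$ for all $x$ near $x_0$.
If $\varepsilon'$ is small, repeated use of Lemma~\ref{lem:decay} gives matrices $A_j=A_j(x)$ with
\[
 E(x,\theta^jr,A_j)\le\theta^{2\alpha j}\varepsilon',\qquad|A_{j+1}-A_j|\le C_*\theta^{\alpha j}\sqrt{\varepsilon'} .
\]
The second estimate keeps them in $\K$. Since $\Psi(F)\ge c|F-\Id|^2$, Campanato's criterion shows that $D\varphi$ is $\alpha$-H\"older near $x_0$,
with values in $\K$.

Let $\Omega_0$ be the set of points near which $\varphi$ is of class $C^1$ with positive Jacobian. It is open, and it consists exactly of the good points.
Thus it has full measure, and $\varphi\in C^{1,\alpha}_{\rm loc}(\Omega_0)$ for every $\alpha<1$.
The variations $\varphi+\tau\zeta$ with $\zeta\in C_0^\infty(\Omega_0;\R^n)$ are admissible for small $\tau$, which gives the Euler--Lagrange equations.
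They are elliptic by \eqref{sqc}, and Schauder theory gives the last assertion.
\end{proof}

\section{Examples}\label{sec:ex}

Here $n=3$, matrices carry the Euclidean norm, and $J=\det F$.
Our first example starts from the energy of Ogden type
\[
 W_1(F)=a|F|^p+b|\Adj F|^q+cJ^r+dJ^{-m},
\]
with $a,b,c,d,m>0$, $p>3$ and $q,r\ge1$. Up to notation, these are the growth terms of \cite{Ball81,MV}.
The same energy, evaluated on the inverse deformation, has the density
\[
 W_1^*(F)=J\,W_1(F^{-1})=a\frac{|\Adj F|^p}{J^{p-1}}+b\frac{|F|^q}{J^{q-1}}+cJ^{1-r}+dJ^{1+m}.
\]
Each of the eight terms is smooth on $\M$, polyconvex, and submultiplicative up to a constant.
Hence a suitable multiple $\Phi$ of $W_1+W_1^*$ satisfies \eqref{G}. For every $\epsilon>0$, the frame-indifferent and isotropic function
$W=W_1+\epsilon W_1^*$ satisfies \eqref{growth}.

This function is strongly quasiconvex. Indeed, let $A\in\K$, and let $R_A$ be $W$ minus an affine function of the minors that supports $W$ at $A$.
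We take the sum of such functions for the eight terms; their coefficients are bounded for $A\in\K$. Then
\[
 R_A(F)\ge c_\K|F-A|^2,\qquad R_A(F)\ge W(F)-C_\K(1+|F|^3),
\]
the first inequality coming from the term $a|F|^p$. Use the first inequality where $\Phi(F)$ is bounded. Where $\Phi(F)$ is large, use the second,
together with $|F|^3\le C\Phi(F)^{3/p}$. This gives $R_A(AF)\ge c_\K\Psi(F)$. Since minors are null Lagrangians, \eqref{sqc} follows.

By Corollary~\ref{cor:exist} and Theorem~\ref{thm:reg}, for homeomorphic Dirichlet data as in that corollary, the minimizers for $W$ are homeomorphisms.
They are $C^\infty$-diffeomorphisms, and classical equilibria, on an open set of full measure.
The same argument applies to the model \eqref{model} in any dimension.
It also applies after adding any smooth quasiconvex function $W_0$ with $0\le W_0\le C\Phi$.

Our second example is a material with several phases. Let $\Phi$ be given by \eqref{model}, let $U_1,\dots,U_k\in\M$, and put
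\[
 W_2(F)=\Phi(F)\min\Bigl\{1,\dist^2\Bigl(F,\bigcup_{i=1}^kSO(3)U_i\Bigr)\Bigr\}.
\]
This function satisfies \eqref{growth} but in general is not quasiconvex. Its envelope is not known explicitly, and it is not known to be
polyconvex, as the theorem of \cite{CD} would require. Since $\Phi$ is polyconvex, $W_2^{\qc}\ge c\Phi-C$.
Therefore weak limits of sequences of bounded energy lie in $\F(\Omega)$, and Theorem~\ref{thm:relax} gives
\[
 \inf_{\A(\overline\varphi)}\int_\Omega W_2(D\varphi)\,dx=\min_{\A(\overline\varphi)}\int_\Omega W_2^{\qc}(D\varphi)\,dx .
\]
For homeomorphic data as above, the relaxed minimizers and the microstructures that approximate them are all homeomorphisms.

\appendix

\section{Appendix. Geometry of the boundary layer}\label{app}

We prove Lemma~\ref{lem:imm}. A {\it formal immersion} on an open set $V\subset\R^n$ is a pair of smooth mappings
$f\colon V\to\R^n$, $F\colon V\to\M$. It is {\it holonomic} where $F=Df$.
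We use the relative $h$-principle for immersions of open manifolds, due to Hirsch, Po\'enaru, Phillips and Gromov, in the following form
\cite[Section~7.2]{EM}.

\begin{theorem}\label{thm:h}
Let $P\subset V$ be a compact polyhedron such that no component of $V\setminus P$ is relatively compact in $V$.
Then every formal immersion on $V$ which is holonomic near $P$ can be joined to a holonomic one
by a smooth homotopy of formal immersions that is constant near $P$.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:imm}]
By scaling, assume that $h=1$. Take the maximal dyadic cubes $Q\subset G$ with $\ell_Q\le1$ and $\dist(Q,\partial G)\ge\operatorname{diam}Q$.
They tile $G$, and $\dist(Q,\partial G)\le4\operatorname{diam}Q$ if $\ell_Q<1$. Hence the sides of touching cubes differ at most by a factor $4$.
Let $Q^*$ be the open cube concentric with $Q$ and of side $1.1\,\ell_Q$. It lies in $G$, meets only cubes touching $Q$, and misses the balls
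$B(x_{Q'},\ell_{Q'}/32)$ for $Q'\ne Q$. Call $Q$ and $Q'$ {\it neighbours} if $Q^*$ and $Q'^*$ meet.
Call $Q$ a boundary cube if it, or one of its neighbours, has side less than $1$. These cubes lie within a bounded distance of $\partial G$.

Let $\{\phi_Q\}$ be the partition of unity subordinate to $\{Q^*\}$ obtained by normalizing rescaled copies of one bump function.
Let $z_Q\in\mathbb Z^n$ be the lowest vertex of the unit dyadic cube containing $Q$. Put $f_Q(x)=x$ if $\ell_Q=1$, and $f_Q\equiv z_Q$ otherwise.
We start from the formal immersion
\[
 f=\sum_Q\phi_Qf_Q,\qquad F=\sum_Q\phi_Q\,\ell_Q^{-1}\,\Id .
\]
It equals $(\id,\Id)$ near every cube which is not a boundary cube. We regard those cubes as already treated.
The {\it pattern} of a formal immersion at $Q$ is the pair
\[
 \xi\mapsto\bigl(f(x_Q+\ell_Q\xi)-z_Q,\ \ell_QF(x_Q+\ell_Q\xi)\bigr),\qquad x_Q+\ell_Q\xi\in Q^* .
\]
Up to scaling there are finitely many possible configurations of the neighbours $Q'$ of $Q$, and finitely many values of $z_{Q'}-z_Q$.
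So the initial patterns belong to a finite set depending only on $n$.

Colour the boundary cubes with a number of colours depending only on $n$, so that distinct neighbours have different colours.
We treat the colours one at a time. We maintain the property that $(f,F)$ is holonomic near each treated cube $Q$,
with the ball $B(x_Q,\ell_Q/32)$ removed if $Q$ is a boundary cube.

Let $Q$ have the current colour, and let $Q^{**}$ be the concentric closed cube of side $1.05\,\ell_Q$.
Put $V=Q^*\setminus\{x_Q\}$, and let $P$ be the part of $Q^{**}$ covered by treated cubes. Then $(f,F)$ is holonomic near $P$.
Every component of $V\setminus P$ contains either the punctured interior of $Q$ or the shell $Q^*\setminus Q^{**}$,
because no other cube is contained in $Q^*$. So Theorem~\ref{thm:h} gives a homotopy $(f_s,F_s)$, $0\le s\le1$, on $V$.
Take a smooth function $\chi$ with values in $[0,1]$ and compact support in $\operatorname{int}Q^{**}\setminus\{x_Q\}$, equal to $1$ near $Q\setminus B(x_Q,\ell_Q/32)$.
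Replace $(f,F)(x)$ by $(f_{\chi(x)},F_{\chi(x)})(x)$. The new formal immersion is defined on all of $G$, is unchanged near the treated cubes,
and is holonomic near $Q\setminus B(x_Q,\ell_Q/32)$.

The modifications for cubes of one colour have disjoint supports. We choose the rescaled homotopy and the rescaled function $\chi$ once and for all
for each pair consisting of a pattern and a rescaled set $P$. Then the new pattern at any cube is determined by its old pattern and by the old patterns,
colours and relative positions of the cubes near it. By induction, after each colour the patterns belong to a finite set depending only on $n$.

Let $\pi$ be the final mapping $f$. It is the identity on the cubes that are not boundary cubes, and $D\pi\in\M$ outside the balls $B(x_Q,\ell_Q/32)$.
Since there are finitely many patterns, $|\pi-z_Q|\le C$ on $Q$. For the same reason, outside these balls,
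\[
 |D\pi|\le C/\ell_Q,\qquad|(D\pi)^{-1}|\le C\ell_Q,\qquad|D^2\pi|\le C/\ell_Q^2\qquad\text{on }Q .
\]
The inverse function theorem now gives the second assertion of the lemma, with $r_0$ and $C_1$ depending only on $n$.
\end{proof}

\end{document}
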